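# Degrees of the number fields in Lafforgue's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal L$ be an irreducible lisse $\overline{\mathbb Q}_\ell$-sheaf, with determinant of finite order, on a curve over $\mathbb F_q$. By a theorem of L. Lafforgue, its Frobenius polynomials generate a number field. The function field analogue of Maeda's conjecture predicts that this field is large unless the curve is special. We prove a form of this prediction in every rank. Fix $r,d,n$, and suppose that the genus $g$ and the characteristic are large in terms of them. Then, outside a proportion $O(q^{-\delta})$ of the $n$-pointed curves of genus $g$ over $\mathbb F_q$, every such sheaf of rank $r$ with infinite monodromy has a field of degree greater than $d$. The proof is a sieve over the primes of the compatible system.

## Introduction

The Langlands correspondence over function fields attaches a number field to each irreducible lisse sheaf on a curve whose determinant has finite order. It also provides a companion of the sheaf at each finite place of that field away from the characteristic. We use this result in the following form.

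**Theorem (L. Lafforgue, [L] Théorème VII.6).** *Let $X$ be a smooth curve over a finite field of characteristic $p$. Let $\mathcal L$ be an irreducible lisse $\overline{\mathbb Q}_\ell$-sheaf of rank $r$ on $X$, with determinant of finite order.*

1. *The coefficients of the polynomials $\det(1-T\,\mathrm{Frob}_x,\mathcal L)$, for $x$ a closed point of $X$, generate a number field $E(\mathcal L)$.*
2. *If $\alpha$ is an eigenvalue of $\mathrm{Frob}_x$, then every complex conjugate of $\alpha$ has absolute value $1$, and $(\#\kappa(x))^r\alpha$ is an algebraic integer.*
3. *For each finite place $\lambda\nmid p$ of $E=E(\mathcal L)$, there is an irreducible lisse $\overline{E}_\lambda$-sheaf $\mathcal L_\lambda$ on $X$ with the same Frobenius polynomials as $\mathcal L$.*

Chin [Chi] proved that the companions can all be defined over the completions of one finite extension of $E(\mathcal L)$. Neither theorem says how large $E(\mathcal L)$ is.

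A projective curve of genus $g\ge2$ over $\mathbb F_q$ carries many such sheaves: in each rank their number grows like a power of $q$ (Drinfeld in rank two, Yu [Y] in general). Kontsevich's computations in rank two ([Kon] §0.1) suggest that, on a typical curve, they fall into very few Galois orbits. This is the function field analogue of Maeda's conjecture, discussed by Lam in [La1]. It predicts in particular that a typical curve has no sheaf with a small field, apart from those coming from finite covers.

**Definition.** Let $(\overline X,x_1,\dots,x_n)$ be a smooth projective geometrically connected curve over $\mathbb F_q$ with $n$ distinct rational points, and put $X=\overline X-\{x_1,\dots,x_n\}$. We call it *$(r,d)$-special* if $X$ carries an irreducible lisse $\overline{\mathbb Q}_\ell$-sheaf $\mathcal L$ of rank $r$, for some $\ell\ne p$, with determinant of finite order, with infinite monodromy group, and with $[E(\mathcal L):\mathbb Q]\le d$.

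No condition is placed on the ramification at the points $x_i$.

**Main Theorem.** *Let $r\ge2$, $d\ge1$ and $n\ge0$. There are integers $g_0$ and $p_0$ with the following property. For each $g\ge g_0$ there are $C,\delta>0$ such that, for every finite field $\mathbb F_q$ of characteristic $p>p_0$, the number of isomorphism classes of $(r,d)$-special $n$-pointed curves of genus $g$ over $\mathbb F_q$ is at most*
$$C\,q^{\,3g-3+n-\delta}.$$

The total number of these pointed curves is asymptotic to $q^{3g-3+n}$ for $g\ge3$. The theorem has a consequence which makes no mention of number fields.

**Corollary.** *Given $b$ and $n$, let $g$ and $p$ be sufficiently large. There is $\delta=\delta(b,n,g)>0$ such that the following holds outside a proportion $O(q^{-\delta})$ of the $n$-pointed curves of genus $g$ over $\mathbb F_q$. For every smooth proper morphism $f:Y\to X$, each sheaf $R^if_*\overline{\mathbb Q}_\ell$ of rank at most $b$ has finite geometric monodromy.*

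The closest earlier results are due to Lam and concern rank two. In [La2] he treats sheaves with infinite monodromy at the punctures. For fixed $g,n,p$, he shows that only finitely many of their fields have a given degree and are unramified at $p$. In [La1] he treats sheaves pulled back from a fixed quaternionic Shimura variety, on curves of genus two and on four-punctured lines. Both papers rest on families of abelian varieties, which are not available in general rank.

Over $\mathbb C$, Landesman and Litt [LL] prove that an analytically very general curve carries no local system of geometric origin with infinite monodromy and rank less than $2\sqrt{g+1}$. By Lafforgue's work, the same statement is false over finite fields. The Corollary is a substitute for it. In both settings the genus has to be large compared with the rank, because of the Kodaira–Parshin construction.

We do not prove the full analogue of Maeda's conjecture. Our $g_0$ depends on $d$, and small characteristics are excluded.

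The idea of the proof is as follows. A sheaf with a small field has companions with small residue fields at *all* primes $\ell\neq p$. Their reductions give short cycles of Frobenius on certain finite sets $\Omega_\ell$ of covers of the curve (proposition 2 of §1). On the other hand, the mapping class group acts on the sets $\Omega_\ell$ through independent alternating groups, in a genus which does not depend on $\ell$ (proposition 4 of §2 and proposition 9 of §3). A random permutation has no short cycle with probability bounded below, so a sieve applies; this is carried out in §4.

For one fixed finite simple group, and genus large in terms of that group, the alternating monodromy is a theorem of Dunfield and Thurston [DT], whose outline we follow. Sieving Frobenius elements by their reductions modulo $\ell$ goes back to Chavdarov [Cha] and Kowalski [Kow]. We count points on Hurwitz spaces as in [EVW].

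## §1. Residual Monodromy Groups

We fix $r,d,n$ and put $R=rd$. A quantity is *bounded* if it is bounded in terms of $r,d,n$, and *$g$-bounded* if it is bounded in terms of $r,d,n,g$. Constants implied by $O(\cdot)$ are $g$-bounded. Unless we say otherwise, "$\ell$ is large" means that $\ell$ exceeds a suitable bounded quantity. A *section* of a group is a quotient of a subgroup.

We recall the theorem of Larsen and Pink ([LP] Theorem 0.2). There is $J=J(R)$ such that every subgroup $G$ of $\mathrm{GL}_R(\mathbb F_\ell)$ has normal subgroups $G_3\subseteq G_2\subseteq G_1$ with the following properties:

- $[G:G_1]\le J$;
- $G_1/G_2$ is a product, possibly empty, of simple groups of Lie type in characteristic $\ell$;
- $G_2/G_3$ is abelian, and $G_3$ is an $\ell$-group.

Hence a non-abelian simple section of $\mathrm{GL}_R(\mathbb F_\ell)$ has order at most $J$ or is of Lie type in characteristic $\ell$. In the second case its order is at most $\ell^{R^2}$, so its rank and the degree of its field over $\mathbb F_\ell$ are bounded.

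A compatible system leaves us free to choose the primes $\ell$. We use those for which $\mathrm{GL}_R(\mathbb F_\ell)$ has only short chains of subgroups.

**Lemma 1.** *There are an integer $B\ge1$ and real numbers $0<c\le 1$ and $\kappa$, depending only on $R$, with the following property. Call a prime $\ell$ **good** if $\#\mathrm{GL}_R(\mathbb F_\ell)$ is the product of a divisor of $B$ and of primes $\ge\ell^c$. For large $z$, the interval $(z,2z]$ contains at least $z/(\log z)^\kappa$ good primes.*

*Proof of Lemma 1.* The order in question is a power of $\ell$ times $\Phi(\ell)$, where $\Phi(T)=\prod_{j=1}^R(T^j-1)$. Let $e=\deg\Phi$, and let $w$ be the product of the primes $\le2e+1$. Let $B$ be the part of $\Phi(w+1)$ composed of these primes. If $\ell\equiv w+1 \pmod{Bw}$, then the corresponding part of $\Phi(\ell)$ is also $B$.

We sift the primes $\ell\in(z,2z]$ in this progression by the primes $t>2e+1$, removing $\ell$ when $t\mid\Phi(\ell)$. At most $e$ of the $t-1$ invertible classes modulo $t$ are removed, so the sieve has dimension at most $e$. The Bombieri–Vinogradov theorem gives it level of distribution $z^{1/3}$. By the fundamental lemma ([FI] Lemma 6.8), for some small $c'>0$, at least a constant times $z/(\log z)^{e+1}$ primes survive the sifting by all $t<z^{c'}$. Take $c=c'/2$ and $\kappa=e+2$. ∎

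Let $\ell$ be good and let $P$ be a section of $\mathrm{GL}_R(\mathbb F_\ell)$. Then:

- **(G1)** $\#P$ has at most $\Lambda:=\lceil\log_2B+R^2/c\rceil$ prime factors, counted with multiplicity. So chains of subgroups of $P$ have length at most $\Lambda$.
- **(G2)** If $v\in P$ and $v^B\ne1$, then some power of $v$ has prime order $\ge\ell^c$.

Let $\pi$ be either the geometric fundamental group of an $n$-punctured curve, or the fundamental group of a compact oriented surface with $n$ boundary circles. In the second case, "inertia group" means the group generated by a boundary loop.

**Definition.** A normal subgroup $K$ of finite index in $\pi$ (open, in the first case) is *of type $\ell$* if $H=\pi/K$ satisfies:

- (a) $H$ is a section of $\mathrm{GL}_R(\mathbb F_\ell)$;
- (b) $H$ has a minimal normal subgroup $N$, of index at most $J$ and with trivial centralizer, which is a power of a simple group of Lie type in characteristic $\ell$;
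- (c) the images in $H$ of the inertia groups have exponent dividing $B\ell$.

By (b), every non-trivial normal subgroup of $H$ contains $N$.

Put $p_0=\max(B,J)$, and let $q$ be a power of a prime $p>p_0$. We call a large good prime $\ell$ *admissible for $q$* if $\#\mathrm{GL}_R(\mathbb F_\ell)$ is prime to $p$ and its greatest common divisor with $q^{r!}-1$ divides $B$.

**Proposition 2.** *Let $X/\mathbb F_q$ be $(r,d)$-special of genus $g$, with $q$ larger than a suitable $g$-bounded quantity. For all but $O(\log q)$ of the admissible primes $\ell$, the group $\pi_1(X\otimes\overline{\mathbb F}_q)$ has a subgroup of type $\ell$ whose orbit under Frobenius has at most $J$ elements.*

*Proof of Proposition 2.* Let $\mathcal L$ be as in the definition of a special curve, and put $E=E(\mathcal L)$. For each admissible $\ell$, choose a place $\lambda\mid\ell$ of $E$. The semisimplified reduction $\bar\rho_\lambda$ of $\mathcal L_\lambda$ has its characteristic polynomials over the residue field $\mathbb F_\lambda$, by Čebotarev's theorem. It is therefore defined over $\mathbb F_\lambda$ ([DS] Lemme 6.13), and its image embeds in $\mathrm{GL}_R(\mathbb F_\ell)$.

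This image has order prime to $p$, and the monodromy of $\mathcal L_\lambda$ is an extension of it by a pro-$\ell$ group. Hence $\mathcal L_\lambda$ is tame. Its monodromy is infinite, since the companions of a sheaf with finite monodromy have finite monodromy. Replacing $\mathcal L$ by one of these companions, we may assume that $\mathcal L$ is tame. We fix a complex embedding of its field of coefficients.

Let $X'\to X$ correspond to the intersection of all open normal subgroups of index $\le J$ in $\pi_1(X)$. Since $p>J$, this cover is tame and of $g$-bounded degree. Let $\mathbb F_{q'}$ be its field of constants, $g'$ its genus and $n'$ its number of geometric punctures.

The geometric monodromy group of $\mathcal L$ has finite index in the arithmetic one, and its identity component is semisimple ([Chi] Proposition 1). So it is not virtually abelian. By Clifford's theorem the geometric constituents of $\mathcal L|_{X'}$ all have the same rank, and this rank is therefore at least $2$.

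Let $\mathrm{Cl}$ be the largest tame abelian quotient of $\pi_1(X')$. By class field theory, its part of degree zero has finite order $h'=O(q'^{\,g'+n'})$. For $y\in X'(\mathbb F_{q'^m})$, let $[y]\in\mathrm{Cl}$ be its Frobenius class and let $\tau(y)\in E$ be its Frobenius trace on $\mathcal L$.

We claim that for some $g$-bounded $m$ there are $y,y'\in X'(\mathbb F_{q'^m})$ with
$$[y]=[y'],\qquad \tau(y)\ne\tau(y').\tag{1}$$
Let $\chi$ run over the $h'$ characters of $\mathrm{Cl}$ which are trivial on a fixed element of degree one. If $\chi\neq1$, it is geometrically non-trivial. The sheaves $\mathcal L\otimes\chi$ have no geometrically trivial constituent. All these sheaves are tame and pure of weight $0$. The Euler characteristic formula and [D] (3.3.1) thus give
$$\sum_y\chi([y])=\delta_{\chi,1}\,q'^m+O(q'^{m/2}),\qquad \sum_y\chi([y])\tau(y)=O(q'^{m/2}).$$
So each class of degree $m$ contains $q'^m/h'+O(q'^{m/2})$ points, and the sum of $\tau$ over these points is $O(q'^{m/2})$.

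Put $m_0=2(g'+n')+2$. If $m\ge m_0$ and $\tau$ is constant on each class, it follows that $\tau=O(1/q)$ on $X'(\mathbb F_{q'^m})$. Suppose this happens for each of $m=m_0,2m_0,\dots,rm_0$, and pick $y\in X'(\mathbb F_{q'^{m_0}})$. The first $r$ power sums of the eigenvalues of $\mathrm{Frob}_y$ are then $O(1/q)$. By Newton's identities, so is their product. But that product has absolute value $1$. This proves the claim.

By part (2) of Lafforgue's theorem, $q'^{mr}(\tau(y)-\tau(y'))$ is a non-zero integer of $E$ of norm at most $q^{O(1)}$. After discarding $O(\log q)$ primes $\ell$, we may assume that $\lambda$ does not divide it. Then (1) shows that $\bar\rho_\lambda(\pi_1(X'))$ is not abelian.

Apply the theorem of Larsen and Pink to the image $G$ of $\bar\rho_\lambda$. By semisimplicity $G_3=1$, so $G_2$ is abelian. Since $\pi_1(X')$ maps into $G_1$, we have $G_1\ne G_2$. The image of $\pi=\pi_1(X\otimes\overline{\mathbb F}_q)$ in $G/G_2$ is normal with cyclic quotient, so it contains the perfect group $G_1/G_2$.

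Let $N$ be the product of one $\pi$-orbit of simple factors of $G_1/G_2$. Let $K$ be the kernel of $\pi\to\mathrm{Aut}(N)$. As $G_1/G_2$ maps onto the inner automorphisms, conditions (a) and (b) hold. A Frobenius element of degree one has a power, of exponent at most $J$, which maps into $G_1$. This power normalizes $N$, and hence $K$.

It remains to check (c). The image in $G$ of the inertia group at $x_i$ is cyclic, with a generator $v$ conjugate to $v^q$. The $q$-th power map therefore permutes the eigenvalues of $v$, so the semisimple part of $v$ has order dividing $q^{r!}-1$. By admissibility this order divides $B$. The unipotent part has order dividing $\ell$. ∎

## §2. Trivial Handles

Write $\Sigma_h^1$ for the compact oriented surface of genus $h$ with one boundary circle. A *handle* is a subsurface homeomorphic to $\Sigma^1_1$. Given a homomorphism from the fundamental group of a surface to a group $P$, we call a subsurface *trivial* if its fundamental group has trivial image. We say that $P$ is *$h$-compressible* if every homomorphism $\pi_1(\Sigma_h^1)\to P$ admits a trivial handle.

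Dunfield and Thurston find trivial handles by the pigeonhole principle, in genus larger than $\#P$. We need a bound which does not depend on $\ell$. We obtain it from the cyclic groups produced by Dehn twists. Such groups, and the factorization of their orders, also play a central role in the work of Bourgain, Gamburd and Sarnak [BGS] on the Markoff surface.

We use three known results. Here $S$ is a finite simple group of Lie type in characteristic $\ell$, of bounded rank, with $\ell$ large.

- **Product theorem** ([PS], [BGT]). There is $\varepsilon_0>0$, depending only on the rank, such that every generating subset $A$ of $S$ satisfies $A^3=S$ or $|A^3|\ge|A|^{1+\varepsilon_0}$.
- **Balog–Szemerédi–Gowers theorem** ([T] Theorem 5.4). There is an absolute constant $C_1$ with the following property. Let $L\ge2$, and let $A$ be a non-empty subset of a finite group with $\sum_y|A\cap Ay|^2\ge|A|^3/2L$. Then there are a symmetric set $D$ and an element $y$ with
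$$|D^3|\le L^{C_1}|D|,\qquad |D|\le L^{C_1}|A|,\qquad |A\cap Dy|\ge L^{-C_1}|A|.$$
- **Gowers' theorem** (in the form given in [NP]). Three subsets of $S$ of cardinality greater than $\ell^{-1/4}|S|$ have product $S$. This holds because the non-trivial complex representations of $S$ have degree at least $(\ell-1)/2$.

**Lemma 3.** *For each $s$ there is $\varepsilon=\varepsilon(R,s)>0$ such that the following holds when $\ell$ is large in terms of $R$ and $s$. Let $S$ be a simple group of Lie type in characteristic $\ell$, with $|S|\le\ell^{R^2}$. Let $Z_1,\dots,Z_s$ be subgroups of prime order $\ge\ell^c$ which generate $S$. If $A\subseteq S$ and $0<|A|\le\ell^{-1/4}|S|$, then $|Z_iA|\ge\ell^\varepsilon|A|$ for some $i$.*

*Proof of Lemma 3.* Suppose not. Put $L=\ell^\mu$, where $\mu>0$ is small in terms of $R$. We shrink $A$ by intersecting it with its translates, a device of Katz and Koester [KK].

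Start with $A_0=A$ and $k_0=\ell^\varepsilon$. Suppose that $|Z_iA_j|\le k_j|A_j|$ for all $i$. We have $\sum_y|A_j\cap A_jy|=|A_j|^2$, and
$$\sum_y|Z_i(A_j\cap A_jy)|\le\sum_y|Z_iA_j\cap Z_iA_jy|\le k_j^2|A_j|^2.$$
Put $k_{j+1}=2sk_j^2$. Call $y$ *regular* if $A_j\cap A_jy$ is non-empty and $|Z_i(A_j\cap A_jy)|\le k_{j+1}|A_j\cap A_jy|$ for all $i$. The regular $y$ contribute at least half of the sum $\sum_y|A_j\cap A_jy|$. If some regular $y$ has $|A_j\cap A_jy|\le|A_j|/L$, put $A_{j+1}=A_j\cap A_jy$ and continue.

The process stops after at most $R^2/\mu$ steps, at a set $A'=A_j$ with
$$\sum_y|A'\cap A'y|^2\ge|A'|^3/2L.$$
Since $k_j\le(2s\ell^\varepsilon)^{2^j}$, we have $k_j\le L$ if $\varepsilon$ is small in terms of $\mu$ and $\ell$ is large.

Let $D$ and $y$ be given by the Balog–Szemerédi–Gowers theorem for $A'$. The set $A'$ meets at most $L|A'|/|Z_i|$ cosets $Z_ia$. One of them therefore contains at least $L^{-C_1-1}\ell^c\ge\ell^{c/2}$ elements of $Dy$. Thus $|D|\ge\ell^{c/2}$, and $D^2$ contains a non-trivial element of each $Z_i$. As the $Z_i$ have prime order, $D$ generates $S$.

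For small $\mu$ we have $|D^3|\le L^{2C_1}|A|<|S|$, and also $|D^3|\le L^{C_1}|D|<|D|^{1+\varepsilon_0}$. This contradicts the product theorem. ∎

**Proposition 4.** *There is a bounded integer $h$ such that, for every large good prime $\ell$, every section of $\mathrm{GL}_R(\mathbb F_\ell)$ is $h$-compressible. A subgroup of a product of $k$ such sections, for possibly different primes, is $h^k$-compressible.*

*Proof of Proposition 4.* Subgroups of $h$-compressible groups are $h$-compressible. If $P/N$ is $h_1$-compressible and $N$ is $h_2$-compressible, then $P$ is $h_1h_2$-compressible. Indeed, in $\Sigma^1_{h_1h_2}$ we find $h_2$ disjoint handles which are trivial for $P/N$. Joining them by arcs, we obtain a copy of $\Sigma^1_{h_2}$ with image in $N$. So the second assertion follows from the first.

A group of prime order is $2$-compressible. For a homomorphism from $H_1(\Sigma_2^1,\mathbb Z)$ to it is a multiple of the intersection product with a primitive class, and a mapping class moves that class into the first handle.

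We now use induction on the number of prime factors of $\#P$, which is at most $\Lambda$ by (G1). By the above, we may assume that $P$ is simple and non-abelian, and that its proper subgroups are $h_1$-compressible with $h_1$ bounded.

Picture $\Sigma_h^1$ as a rectangle with $h$ handles in a row, and use its bottom side $I$ as base point. Vertical cuts divide it into *blocks*. Fix a homomorphism $\varphi$ to $P$. For a block $Y$, let $V(Y)\subseteq P$ be the set of values of $\varphi$ on the non-separating embedded arcs in $Y$ with both ends on $I$, oriented from the left end to the right end. These sets have four properties.

- **(V1)** If $Y'$ is adjacent to $Y$ on the right, then $V(Y\cup Y')$ contains $V(Y)$, $V(Y')$ and $V(Y)V(Y')$. To see this, concatenate two arcs along $I$. The result is embedded, and it is non-separating because some closed curve meets it exactly once.
- **(V2)** If $Y$ has genus $h_1$, then $\varphi(\pi_1Y)$ is generated by $2h_1$ elements of $V(Y)$.
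- **(V3)** If some $v\in V(Y)$ has a power of prime order $t$, then $V(Y)$ contains a coset $Zu$ of a subgroup $Z$ of order $t$. Indeed, close up the arc of value $v$ to a simple closed curve. Apply the powers of the Dehn twist along this curve to an arc which crosses it once.
- **(V4)** If $Y'$ is adjacent to $Y$ on the right and $V(Y)=V(Y')=P$, then $Y\cup Y'$ contains a trivial handle. Choose an arc $\alpha$ in $Y$ of value $1$. In the connected set $Y-\alpha$, choose an arc $\beta$ which starts between the ends of $\alpha$ and ends to their right. Choose an arc $\eta$ in $Y'$ of value $\varphi(\beta)^{-1}$. A regular neighbourhood of $I\cup\alpha\cup\beta\eta$ is a trivial handle.

Cut the surface into *basic* blocks of genus $h_1$. If one of them has proper image in $P$, it contains a trivial handle. So suppose that all of them map onto $P$. By (V2), each basic block has a generating set $W\subseteq V\cup\{1\}$ of bounded size which contains $1$. By (V4), it suffices to show that $V(Y)=P$ whenever $Y$ is a union of sufficiently many consecutive basic blocks, the required number being bounded.

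Suppose that $\#P\le J$. The products $W_1\cdots W_i$ of consecutive generating sets increase strictly until they equal $P$, and (V1) gives the result. We may therefore assume that $P$ is of Lie type in characteristic $\ell$.

*First we find arcs of large order.* Embed $P$ in a general linear group of bounded degree over $\mathbb F_\ell$. Let $\mathcal F$ be the space of functions on $P$ given by polynomials of degree $\le B$ in the matrix entries. It has bounded dimension and is stable under translations. Take $v_0\in V(Y_0)$ for a basic block $Y_0$, and let $W_1,W_2,\dots$ belong to the following basic blocks. Let $\mathcal F_i\subseteq\mathcal F$ be the subspace of functions vanishing on $v_0W_1\cdots W_i$.

These subspaces decrease. If $\mathcal F_{i+1}=\mathcal F_i$, then $\mathcal F_i$ is stable under right translation by $W_{i+1}$, hence by $P$, and so $\mathcal F_i=0$. Thus $\mathcal F_i=0$ for a bounded $i$. The entries of $v\mapsto v^B-1$ lie in $\mathcal F$. They are not all zero, since $P$ has an element of order $\ell>B$. Hence $v^B\neq1$ for some $v\in v_0W_1\cdots W_i$. By (V1), (G2) and (V3), there is a bounded $h_2$ such that, for every union $Y$ of $h_2$ consecutive basic blocks, $V(Y)$ contains a coset $Zu$ with $Z$ of prime order $\ge\ell^c$.

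*Next we make the sets $V$ grow.* Consider such a union $Y$, followed by $\Lambda$ basic blocks with generating sets $W_1,\dots,W_\Lambda$, followed by any block $Y'$. By (V1), the set $V$ of the whole contains $Zuw\,V(Y')$ for every $w\in W_1\cdots W_\Lambda$.

Let $P_i$ be the subgroup generated by the groups $(uw)^{-1}Z(uw)$ with $w\in W_1\cdots W_i$. The $P_i$ are non-trivial and increase. If $P_{i+1}=P_i$, then $W_{i+1}$ normalizes $P_i$, so $P_i=P$ by simplicity. By (G1), $P_\Lambda=P$.

Apply lemma 3 to these boundedly many conjugates of $Z$ and to $A=V(Y')$. Either $|V(Y')|>\ell^{-1/4}|P|$, or $|Zuw\,V(Y')|\ge\ell^\varepsilon|V(Y')|$ for some $w$. We repeat this at most $R^2/\varepsilon$ times. It follows that every union $Y$ of a suitable bounded number of consecutive basic blocks has $|V(Y)|>\ell^{-1/4}|P|$. By Gowers' theorem and (V1), three consecutive such unions have $V=P$. ∎

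## §3. Orbits of the Mapping Class Group

Let $\Sigma$ be a compact oriented surface of genus $g$ with $n$ boundary circles, and put $\pi=\pi_1(\Sigma)$. Let $\Gamma$ be its mapping class group, the boundary being fixed pointwise. We identify conjugacy classes of surjections $\pi\to P$ with connected principal $P$-bundles on $\Sigma$.

We shall twice use a *handle slide*. Suppose that a handle has standard loops $a,b$ with $\varphi(a)=1$. Cut along $a$, and push one of the two resulting holes around a loop $w$ in the complement of the handle. This mapping class leaves $\varphi$ unchanged on $a$ and on the complement, and replaces $\varphi(b)$ by $\varphi(b)\varphi(w)$.

**Proposition 5.** *Let $P$ be an $h$-compressible finite group, and let $g\ge2h$. Let $\xi,\xi'$ be connected principal $P$-bundles on $\Sigma$, with a given isomorphism over $\partial\Sigma$. Suppose that the bundle on $\Sigma\cup_\partial(-\Sigma)$ obtained by gluing them has class zero in $H_2(P,\mathbb Z)$. Then $\xi$ and $\xi'$ lie in the same $\Gamma$-orbit.*

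*Proof of Proposition 5.* To *stabilize* a bundle is to replace a disc in the surface by a trivial handle. This operation is well defined on orbits.

We first recall Livingston's argument that $\xi$ and $\xi'$ become equivalent after several stabilizations ([Li]; see also [DT] §6). The second oriented bordism group of $BP$ is $H_2(P,\mathbb Z)$. So there is a connected three-dimensional cobordism from $\xi$ to $\xi'$, which is a product over $\partial\Sigma$. It has a decomposition with handles of index one and two only. The middle surface is obtained from either end by attaching the same number of tubes, and the bundle is trivial around the meridian of each tube. Since $\xi$ and $\xi'$ are connected, handle slides turn these tubes into trivial handles. Thus the bundle on the middle surface is an iterated stabilization of both $\xi$ and $\xi'$.

It remains to show that stabilization from any genus $g\ge2h$ is injective on orbits. Let $\zeta$ be a bundle on the surface $\Sigma^+$ of genus $g+1$. For a trivial handle $T$, let $\zeta_T$ be the orbit in genus $g$ obtained by replacing $T$ by a disc. We must show that $\zeta_T$ does not depend on $T$. If $T$ and $T'$ are disjoint, then $\zeta_T=\zeta_{T'}$, because each is the stabilization of the bundle obtained by removing both handles.

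Consider the graph whose vertices are the isotopy classes of copies of $\Sigma_h^1$ in the interior of $\Sigma^+$, two being adjacent if they have disjoint representatives. Each vertex contains a trivial handle, and each handle is disjoint from some vertex. So it is enough to prove that the graph is connected. We use the method of Putman [Pu].

The mapping class group is transitive on vertices. Let $Y\subset Y'$ consist of the first $h$ and the first $h+1$ handles. The standard generators ([FM] §4.4) are twists along curves, each of which is disjoint from $\partial Y$ or contained in $Y'$. A twist of the first kind fixes the vertex $Y$. Since $g+1\ge2h+1$, there is a vertex $Y''$ disjoint from $Y'$. For a twist $f$ of the second kind, both $Y$ and $f^{\pm1}(Y)$ are adjacent to $Y''$. Hence each generator preserves the component of $Y$, and the graph is connected. ∎

**Lemma 6.** *Let $\ell$ be large, and let $N$ be a section of $\mathrm{GL}_R(\mathbb F_\ell)$ which is a power of a simple group of Lie type in characteristic $\ell$. The following quantities are bounded:*

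1. *the number of possibilities for $N$, and the orders of $\mathrm{Out}(N)$ and $H_2(N,\mathbb Z)$;*
2. *the number of $N$-conjugacy classes of elements $v\in\mathrm{Aut}(N)$ with $v^{B\ell}=1$.*

*Proof of Lemma 6.* The number of factors, their rank and the degree of their field are bounded. So (1) follows from Steinberg's description of the automorphisms and Schur multipliers of the groups of Lie type [St].

By restriction of scalars, $N$ is a subgroup of bounded index in $\mathbf N(\mathbb F_\ell)$, where $\mathbf N$ is an adjoint semisimple group of bounded dimension. The same description gives $\mathrm{Aut}(N)=\mathbf A(\mathbb F_\ell)$, where $\mathbf A=\mathbf{Aut}(\mathbf N)$. Over $\overline{\mathbb F}_\ell$, the group $\mathbf A$ comes from a finite list of group schemes over $\mathbb Z$.

In characteristic zero, the elements $v$ of $\mathbf A$ with $v^B$ unipotent form finitely many $\mathbf N$-orbits. Indeed, there are finitely many classes of elements of order dividing $B$, and each of their reductive centralizers has finitely many unipotent classes. By constructibility, the number of these orbits remains bounded for large $\ell$, and so do the numbers of components of their stabilizers. Lang's theorem now bounds the number of $\mathbf N(\mathbb F_\ell)$-orbits on their rational points. This gives (2). ∎

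Let $\Omega_\ell$ be the finite set of subgroups of type $\ell$ in $\pi$. The group $\Gamma$ acts on it. For $K\in\Omega_\ell$, let $M(K)$ be the inverse image in $\pi$ of the minimal normal subgroup of $\pi/K$. It has index at most $J$. Write $\Omega_\ell(M)$ for the set of $K$ with $M(K)=M$. From now on, $h$ is the integer of proposition 4.

**Proposition 7.** *There is a bounded integer $C_0$ with the following property. Let $k\ge0$ and $g\ge2h^{k+1}$. Let $\ell,\ell_1,\dots,\ell_k$ be large good primes, let $K_i\in\Omega_{\ell_i}$, and let $M$ be a normal subgroup of $\pi$. Then the common stabilizer of $M,K_1,\dots,K_k$ in $\Gamma$ has at most $C_0$ orbits on $\Omega_\ell(M)-\{K_1,\dots,K_k\}$. Each of these orbits has at least $\ell$ elements.*

The essential point is that $C_0$ does not depend on $k$.

*Proof of Proposition 7.* Put $U=M\cap K_1\cap\dots\cap K_k$, $P'=\pi/U$ and $Q=\pi/M$. Let $K\in\Omega_\ell(M)$ be different from the $K_i$, and put $H=\pi/K$ and $N=M/K$.

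We claim that $UK=M$. Otherwise $U\subseteq K$, by the minimality of $N$. Now if $K$ contains the intersection of two normal subgroups, it contains one of them. For otherwise both of their images in $H$ would contain $N$, and these images commute. Since $K$ does not contain $M$, it contains some $K_i$. But the proper quotients of $\pi/K_i$ have order at most $J<\#H$. So $K=K_i$, a contradiction.

It follows that $\pi$ maps onto $P=P'\times_QH$. This group embeds in $H\times\prod_i\pi/K_i$, so it is $h^{k+1}$-compressible.

As $N$ has trivial centralizer, $H=\mathrm{Aut}(N)\times_{\mathrm{Out}(N)}Q$. By lemma 6, there are boundedly many possibilities for $H\to Q$. Fix a model for each, and for each $K$ choose a surjection $\varphi_K:\pi\to H$ over $Q$ with kernel $K$. We sort the subgroups $K$ according to the model, and according to the $N$-conjugacy classes of the values of $\varphi_K$ on $n$ fixed boundary loops. By condition (c) and lemma 6, the number of sorts is bounded.

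Fix a sort and a member $K_0$ of it. Each $K$ of this sort gives a connected $P$-bundle $\xi_K$. There is an isomorphism of $\xi_K$ with $\xi_{K_0}$ over $\partial\Sigma$ which induces the identity on their common $P'$-bundle. We choose one and glue, obtaining a class $o(K)\in H_2(P,\mathbb Z)$. Its image in $H_2(P',\mathbb Z)$ is the class of a double, which is zero.

Since $N$ is perfect, the Hochschild–Serre spectral sequence shows that the kernel of $H_2(P,\mathbb Z)\to H_2(P',\mathbb Z)$ is a quotient of $H_2(N,\mathbb Z)$. So $o(K)$ takes boundedly many values. Gluing $\xi_K$ to $\xi_{K'}$ by the composite boundary isomorphism gives the class $o(K)-o(K')$. If this vanishes, proposition 5 gives a mapping class carrying $\xi_K$ to $\xi_{K'}$. It carries $K$ to $K'$. It preserves the $P'$-bundle, so it fixes $M,K_1,\dots,K_k$. This bounds the number of orbits.

Finally, the surjection $\pi\to P$ attached to $K$ has a trivial handle, with loops $a,b$, and it is surjective on the complement of that handle. By handle slides we can give $b$ any value $\nu\in N\subseteq P$, while keeping the values on $a$ and on the complement. These slides preserve the map to $P'$. They give distinct kernels of $\pi\to H$ for distinct $\nu$. Indeed, if $w$ is a loop in the complement with value $\nu$, then $bw^{-1}$ lies in the kernel for $\nu$ and in none of the others. So the orbit of $K$ has at least $\#N\ge\ell$ elements. ∎

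**Lemma 8.** *Let a group $G$ act on a disjoint union of finite sets $\Delta_1,\dots,\Delta_b$, permuting them. Let $m>\max(6,2^b\,b!)$. Suppose that:*

1. *each $\Delta_i$ has at least $m$ elements, and its stabilizer induces on it a group containing $\mathrm{Alt}(\Delta_i)$;*
2. *for $\omega\in\Delta_i$, the orbit of any point outside $\Delta_i$ under the stabilizer $G_\omega$ has at least $m$ elements.*

*Then the image of $G$ contains $\prod_i\mathrm{Alt}(\Delta_i)$.*

*Proof of Lemma 8.* Let $G'$ be the subgroup which preserves each $\Delta_i$ and acts on it by even permutations. Its index is less than $m$. A proper subgroup of $\mathrm{Alt}(\Delta_i)$ has index at least $m$, so $G'$ maps onto each $\mathrm{Alt}(\Delta_i)$.

Suppose that its image in $\mathrm{Alt}(\Delta_i)\times\mathrm{Alt}(\Delta_j)$ is proper, with $i\neq j$. By Goursat's lemma it is the graph of an isomorphism. As $m>6$, this isomorphism comes from a bijection $\Delta_i\to\Delta_j$. Then $G'_\omega$ fixes a point of $\Delta_j$, which contradicts (2). A subgroup of a product of perfect groups which maps onto each pair of factors is the whole product. ∎

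We put $g_0=2h^{5C_0+6}$.

**Proposition 9.** *Let $g\ge g_0$, and consider good primes $\ell$ larger than a suitable $g$-bounded quantity. Each $\Omega_\ell$ has a partition into a $g$-bounded number of parts $\Delta$, each with at least $\ell$ elements, such that the groups $A_\ell=\prod_\Delta\mathrm{Alt}(\Delta)$ satisfy:*

1. *$A_\ell$ is the subgroup generated by the $3$-cycles in the image of $\Gamma$ in $\mathrm{Sym}(\Omega_\ell)$;*
2. *for $\ell\ne\ell'$, the image of $\Gamma$ in $\mathrm{Sym}(\Omega_\ell)\times\mathrm{Sym}(\Omega_{\ell'})$ contains $A_\ell\times A_{\ell'}$.*

*Proof of Proposition 9.* Fix $M$ with $\Omega=\Omega_\ell(M)$ non-empty. Let $G$ be the group induced on $\Omega$ by the stabilizer of $M$. For $\Theta\subseteq\Omega$ with $|\Theta|\le5C_0+5$, proposition 7 says that the pointwise stabilizer $G_\Theta$ has at most $C_0$ orbits on $\Omega-\Theta$, all of size at least $\ell$.

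Start with $\Theta=\emptyset$. Whenever adding at most five points to $\Theta$ increases the number of these orbits, add them. We stop at a set $\Theta$ with $|\Theta|\le5C_0$. The orbits are too large to disappear when five more points are fixed, so none of them can split. Hence $G_\Theta$ is $6$-transitive on each of its orbits $O$ in $\Omega-\Theta$. By the classification of finite simple groups, a $6$-transitive group contains the alternating group (see [Ca] §5). Lemma 8 and proposition 7 now show that $G_\Theta$ contains $\prod_O\mathrm{Alt}(O)$.

A permutation group generated by $3$-cycles is the product of the alternating groups of its orbits. Apply this to the normal subgroup of $G$ generated by all its $3$-cycles, and take the orbits as the parts of $\Omega$. Every $G$-orbit has more than $|\Theta|$ elements, so every point lies in a $G$-translate of some $O$. Therefore each part has at least $\ell$ elements. Each part then meets, and so contains, some $O$. Thus $\Omega$ has at most $C_0$ parts.

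The number of subgroups $M$ is $g$-bounded, so we obtain a partition of $\Omega_\ell$ of the required size. It is canonical, so $\Gamma$ permutes its parts. The stabilizer of a part induces at least the alternating group on it. Lemma 8 applies to the parts of $\Omega_\ell\sqcup\Omega_{\ell'}$, because its second hypothesis follows from proposition 7 with $k=1$. This proves (2), and in the same way $A_\ell$ lies in the image of $\Gamma$. A $3$-cycle in that image preserves the partition, so its support lies in one part. This proves (1). ∎

## §4. Proof of Main Theorem

Let $g\ge g_0$, and let $q$ be a power of a prime $p>p_0$. By enlarging $C$, we may assume that $q$ exceeds any given $g$-bounded quantity. Let $\mathcal M$ be the moduli stack of smooth $n$-pointed curves of genus $g$ over $\mathbb Z_p$, and put $D=3g-3+n$. For a function $u$ on the isomorphism classes in $\mathcal M(\mathbb F_q)$, write
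$$\int u=\sum_s\frac{u(s)}{\#\mathrm{Aut}(s)}.$$
The orders $\#\mathrm{Aut}(s)$ are $g$-bounded, so it suffices to count special curves with these weights.

We choose an embedding $\overline{\mathbb Q}_p\to\mathbb C$ and a complex base point. This gives a homomorphism $\Gamma\to\pi_1(\mathcal M)$. The closure of its image is the image of $\pi_1(\mathcal M\otimes\overline{\mathbb Q}_p)$. It is a normal subgroup, since $\pi_1(\mathcal M\otimes\mathbb Q_p)\to\pi_1(\mathcal M)$ is surjective.

Let $V$ be a complex representation of $\pi_1(\mathcal M)$ with open kernel. We claim that
$$\Bigl|\int\mathrm{Tr}(\mathrm{Frob}_s,V)\Bigr|\le(\dim V^\Gamma)\,q^D+O\bigl(\dim V\cdot q^{D-1/2}\bigr).\tag{2}$$
View $V$ as a lisse adic sheaf, for some prime different from $p$. The stack $\mathcal M$ is the complement of a relative normal crossings divisor in the smooth proper stack of stable curves. The generic points of this divisor have characteristic zero, so $V$ is tame along it by Abhyankar's lemma. Its extension by zero is therefore locally acyclic over $\mathbb Z_p$ ([SGA7] XIII 2.1.11, an étale-local statement). By proper base change, the two geometric fibres of $\mathcal M$ have the same compactly supported cohomology with coefficients in $V$.

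Over $\mathbb C$, the total dimension of this cohomology is $O(\dim V)$, because $\mathcal M_{\mathbb C}$ is a finite quotient of a fixed variety. The top group has dimension $\dim V^\Gamma$. Now (2) follows from the trace formula [Be] and Deligne's bound ([D] (3.3.1)), the latter applied on the coarse moduli space.

Put $z=q^\theta$, where $\theta>0$ will be chosen in terms of $r,d,n,g$. Let $\mathcal P$ be the set of primes in $(z,2z]$ which are admissible for $q$. A good prime $\ell$ in this interval fails to be admissible only if $\#\mathrm{GL}_R(\mathbb F_\ell)$ is divisible by a prime $t\ge z^c$ dividing $p(q^{r!}-1)$. There are $O(\log q)$ such primes $t$. Each confines $\ell$ to boundedly many classes modulo $t$, and so excludes $O(z^{1-c})$ primes. By lemma 1,
$$|\mathcal P|\ge z^{1/2}.\tag{3}$$

For $\ell\in\mathcal P$, the quotients by subgroups of type $\ell$ have order prime to $p$. In a smooth family of pointed curves, the prime-to-$p$ fundamental groups of the fibres are locally constant, together with their inertia subgroups ([SGA1] XIII §2). So the subgroups of type $\ell$ form a finite étale cover of $\mathcal M$, with fibre $\Omega_\ell$. The action of $\Gamma$ on this fibre is the one studied in §3. For $s\in\mathcal M(\mathbb F_q)$, the element $\mathrm{Frob}_s$ has the same cycle type on $\Omega_\ell$ as Frobenius has on the subgroups of type $\ell$ of $\pi_1(X_s\otimes\overline{\mathbb F}_q)$.

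By proposition 9 (1), the image of $\pi_1(\mathcal M)$ normalizes $A_\ell$ and permutes the parts. There are boundedly many quotient groups $H$, and $\pi$ is generated by $2g+n$ elements. Hence $|\Omega_\ell|\le z^{O(1)}$.

For a permutation $\sigma$ of $\Omega_\ell$, let $\mathrm{cyc}(\sigma)$ be the number of its cycles of length at most $J$. For an odd integer $k$, put
$$\psi_\ell(\sigma)=\sum_{j=0}^k(-1)^j\binom{\mathrm{cyc}(\sigma)}{j},\qquad \overline\psi_\ell(\sigma)=\frac1{|A_\ell|}\sum_{a\in A_\ell}\psi_\ell(\sigma a).$$
If $\mathrm{cyc}(\sigma)=0$, then $\psi_\ell(\sigma)=1$. Otherwise $\psi_\ell(\sigma)=-\binom{\mathrm{cyc}(\sigma)-1}{k}\le0$. So proposition 2 gives
$$\sum_{\ell\in\mathcal P}\psi_\ell(\mathrm{Frob}_s)\le O(\log q)\qquad\text{if $s$ is $(r,d)$-special.}\tag{4}$$

We next bound $\overline\psi_\ell(\sigma)$ from below, for $\sigma$ permuting the parts. Let $b$ be a $g$-bounded upper bound for the number of parts, and let $a$ be uniformly distributed in $A_\ell$. In each cycle of parts under $\sigma$, of length $e$ say, choose a part $\Delta$. The permutation $(\sigma a)^e|_\Delta$ is uniformly distributed in a coset of $\mathrm{Alt}(\Delta)$, independently for the different cycles of parts. Its cycles of length $i$ correspond to cycles of $\sigma a$ of length $ei$.

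On at most $|\Delta|-2$ points, prescribed values have the same probability in a coset of $\mathrm{Alt}(\Delta)$ as in $\mathrm{Sym}(\Delta)$. In $\mathrm{Sym}(\Delta)$, the expected number of ordered tuples of distinct cycles of lengths $i_1,\dots,i_j$ is $1/(i_1\cdots i_j)$, provided that $\sum_\nu i_\nu\le|\Delta|$. So, for $j\le k$ and $\ell\ge kJ+2$, the mean of $\binom{\mathrm{cyc}(\sigma a)}{j}$ is $\mu^j/j!$, where
$$\mu=\sum_{\text{cycles of parts}}\ \sum_{1\le i\le J/e}\frac1i\ \le\ bJ.$$
Thus $\overline\psi_\ell(\sigma)$ is a partial sum of the series for $\exp(-\mu)$. We fix a $g$-bounded odd $k$, large enough that
$$\overline\psi_\ell(\sigma)\ge\eta:=\tfrac12\exp(-bJ).\tag{5}$$

Put $u_\ell(s)=\psi_\ell(\mathrm{Frob}_s)-\overline\psi_\ell(\mathrm{Frob}_s)$. By (3), (4) and (5),
$$\sum_{\ell\in\mathcal P}u_\ell(s)\le-\tfrac12\eta\,|\mathcal P|\qquad\text{if $s$ is $(r,d)$-special.}\tag{6}$$

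It remains to estimate the mean square of this sum. By Möbius inversion, $\mathrm{cyc}(\sigma)$ is a fixed linear combination of the traces of $\sigma,\dots,\sigma^J$ on $\mathbb C^{\Omega_\ell}$. Hence
$$\psi_\ell=\sum_\nu a_\nu\,\mathrm{Tr}(\,\cdot\,,V_{\ell,\nu}),$$
where $V_{\ell,\nu}$ runs over the Schur functors of $\mathbb C^{\Omega_\ell}$ of degree at most $kJ$, and the coefficients $a_\nu$ depend only on $k$ and $J$. Averaging over $A_\ell$ replaces each $V_{\ell,\nu}$ by its $A_\ell$-invariants. So
$$u_\ell(s)=\sum_\nu a_\nu\,\mathrm{Tr}(\mathrm{Frob}_s,W_{\ell,\nu}),\qquad W_{\ell,\nu}=V_{\ell,\nu}/V_{\ell,\nu}^{A_\ell}.$$
The $W_{\ell,\nu}$ are representations of $\pi_1(\mathcal M)$ of dimension at most $z^{O(1)}$.

If $\ell\ne\ell'$, then $W_{\ell,\nu}\otimes W_{\ell',\nu'}$ has no $\Gamma$-invariants, by proposition 9 (2). If $\ell=\ell'$, the dimension of the invariants is at most the number of orbits of $A_\ell$ on $\Omega_\ell^{\,j}$, for some $j\le2kJ$. This number is $g$-bounded. Applying (2) to these tensor products, we find a $g$-bounded $C_2>0$, independent of $\theta$, such that
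$$\int\Bigl(\sum_{\ell\in\mathcal P}u_\ell\Bigr)^2=O\bigl(|\mathcal P|\,q^D+|\mathcal P|^2z^{C_2}q^{D-1/2}\bigr).$$

The functions $u_\ell$ are real. By (6) and (3), the number of $(r,d)$-special curves is therefore
$$O\bigl(q^D(z^{-1/2}+z^{C_2}q^{-1/2})\bigr).$$
We take $\theta=1/(2C_2+1)$, so that the two terms are equal. The Main Theorem follows, with $\delta=\theta/2$. ∎

*Proof of the Corollary.* The sheaf $R^if_*\overline{\mathbb Q}_\ell$ has rational Frobenius polynomials and is geometrically semisimple ([D] (3.3.9) and (3.4.1)). So it suffices to treat an irreducible constituent $\mathcal F$, of rank $r\le b$.

Each constituent is a constant twist of a sheaf with determinant of finite order ([D] (1.3.4)). By part (3) of Lafforgue's theorem, any automorphism of $\overline{\mathbb Q}_\ell$ therefore carries its Frobenius polynomials to those of an irreducible Weil sheaf. The polynomials of the direct sum are rational, so these automorphisms permute the constituents. Hence the polynomials of $\mathcal F$ generate a number field of degree at most $b$.

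Let $\alpha$ be an $r$-th root of the value of $\det\mathcal F$ on a divisor of degree one on $X$. Then $\mathcal L=\mathcal F\otimes\alpha^{-\deg}$ has determinant of finite order, and $[E(\mathcal L):\mathbb Q]\le b^2$. If $\mathcal F$ has infinite geometric monodromy, then $r\ge2$ and the curve is $(r,b^2)$-special. We conclude by applying the Main Theorem for each $r$ with $2\le r\le b$. ∎
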